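\documentclass[letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corr}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{opr}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ntn}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\bS}{\mathbb S}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\rE}{\mathrm E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fz}{\mathfrak z}
\newcommand{\op}{\mathsf{op}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\Mod}{\mathbf{Mod}}
\newcommand{\Prl}{\mathbf{Pr}}
\newcommand{\Sect}{\mathsf{Sect}}
\newcommand{\Fun}{\mathsf{Fun}}
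\newcommand{\HH}{\mathrm{HH}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}

\title{The converse of the Deligne conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Hochschild cochains of an associative algebra form an $\rE_2$-algebra. We determine which $\rE_2$-algebras arise in this way. Over the sphere spectrum and over fields algebraic over $\bQ$, all of them do, and the coconnective ones come from ordinary rings. In particular, every non-negatively graded Gerstenhaber algebra over $\bQ$ is the Hochschild cohomology of an associative algebra. Over every other field this fails, and the Hochschild complexes are exactly the centralisers of the ground field in $\rE_2$-rings. We also find all natural operations on Hochschild cohomology. The algebras are extracted from categories of sections over a suitably resolved base.
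\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Hochschild cochains}
Let $A$ be an associative algebra over a field $k$. Gerstenhaber \cite{GER} found that the Hochschild cohomology $\HH^*(A/k)$ carries a commutative product and a compatible Lie bracket of degree $-1$. Deligne asked whether these operations come from an action of the little discs operad on the cochain complex, which we denote $Z(A/k)$. They do \cite{KS,MS}: the complex $Z(A/k)$ is an $\rE_2$-algebra. The same holds for $dg$-algebras and for algebras over any commutative ring spectrum \cite[5.3]{LU}.

This statement has served as a test for the various approaches to homotopy coherent algebra. In particular, it motivated Balzin's derived, or Segal, sections \cite{BALTH}, whose general theory is given in \cite{BAL}. There, an algebraic structure is treated as a section of a family of categories, and is studied after replacing the base of the family by a resolution.

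\subsection*{The converse problem}
The Deligne conjecture gives a lower bound for the structure present on $Z(A/k)$. One would like to know whether this is all the structure there is. The question has two precise forms. Which $\rE_2$-algebras are Hochschild complexes? Does Hochschild cohomology admit natural operations besides those of an $\rE_2$-algebra?

For the first question, there are classes of examples: polyvector fields on smooth affine varieties in characteristic zero, or the cohomology rings of finite simplicial complexes, realised by Gerstenhaber and Schack \cite{GS1}. For the second, the closest result is due to Batanin and Markl \cite{BM}, who showed that the multilinear operations on cochains given by universal formulas form an operad of the homotopy type of $\rE_2$. Their theorem does not say which algebras occur, and it does not concern operations that are not given by such formulas. To our knowledge, neither question has been answered in general. We answer both, and the answers depend on the arithmetic of $k$.

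\subsection*{Summary of results}
The basic case is that of the sphere spectrum $\bS$, for which $Z(A)=Z(A/\bS)$ is topological Hochschild cohomology. We call a spectrum \emph{coconnective} if its positive homotopy groups vanish. This holds for $Z(A)$ whenever $A$ is an ordinary ring. The following is contained in Theorem \ref{thmreal}.

\begin{introthm}\label{introreal}
Every $\rE_2$-ring spectrum $R$ is equivalent, as an $\rE_2$-ring, to $Z(B)$ for some associative ring spectrum $B$. If $R$ is coconnective, then $B$ can be taken to be an ordinary unital ring.
\end{introthm}

This settles the problem over any other base as well. The next statement combines Theorems \ref{thmbase} and \ref{thmfields}.

\begin{introthm}\label{introfields}
Let $k$ be a commutative ring spectrum. An $\rE_2$-algebra over $k$ is the Hochschild complex of a $k$-algebra iff it is the centraliser of a map of $\rE_2$-rings $k\to T$. If $k$ is a field, the following are equivalent:
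\begin{enumerate}
\item $k$ is an algebraic extension of $\bQ$,
\item every $\rE_2$-algebra over $k$ is the Hochschild complex of a $dg$-algebra,
\item every non-negatively graded Gerstenhaber algebra over $k$ is the Hochschild cohomology of an ordinary associative algebra.
\end{enumerate}
\end{introthm}

For example, any Lie algebra over $\bQ$ is $\HH^1$ of an algebra with $\HH^0=\bQ$ and no other Hochschild cohomology. Over $\mathbb C$, every non-negatively graded Gerstenhaber algebra with rational structure constants still occurs. On the other hand, over $\mathbb C$ and over $\mathbb F_p$ there are finite-dimensional commutative algebras that are not the total Hochschild cohomology of any $dg$-algebra.

Hochschild cohomology is Morita invariant and restricts to full subcategories \cite{KELLER}. By a \emph{natural operation} we mean a collection of maps of sets
\[
\HH^{i_1}\times\dots\times\HH^{i_n}\longrightarrow \HH^j,
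\]
defined for all $dg$-categories and compatible with this functoriality. No linearity is assumed. Theorem \ref{thmops} computes these operations over any base, and Corollary \ref{corrops} gives the following.

\begin{introthm}\label{introops}
Let $k$ be a field and $F$ the free $\rE_2$-algebra over $k$ on classes of degrees $i_1,\dots,i_n$. The vector space of natural operations with values in $\HH^j$ is
\begin{enumerate}
\item $H^j(F)$ if $k$ is algebraic over $\bQ$, so that every operation is built from the cup product and the Gerstenhaber bracket,
\item $\prod_{r\geq0}\Hom_k(\Sym^r\Omega^1_{k/\bQ},H^{j-2r}(F))$ if $k$ has characteristic zero,
\item $H^j(F)\oplus H^{j-3}(F)$ if $k$ is perfect of characteristic $p>0$.
\end{enumerate}
\end{introthm}

The algebras that we construct are very large, and our realisation results say nothing about finite-dimensional or finitely generated ones. We also do not treat the centres of $\rE_m$-algebras for $m\geq2$.

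\subsection*{Families and resolutions}
A single $R$-algebra usually has a Hochschild complex much larger than $R$. We therefore consider the family of all finitely generated free $R$-algebras, with all homomorphisms between them. An $n$-cochain of this family is a natural $n$-linear operation on $R$-algebras. We show that these operations are the $R$-linear combinations of the $n!$ monomials, and the resulting complex has cohomology $R$. Next we resolve the base of the family by a poset, and pass to the category of sections of the associated family of module categories. This does not change the Hochschild complex. The algebra $B$ is the endomorphism algebra of a generator of the category of sections.

Several of these steps have precedents. The use of sections and of localisations of the base follows \cite{BAL}. The passage from a diagram over a poset to a single algebra is a spectral version of the comparison theorem of Gerstenhaber and Schack \cite{GS2}, see also \cite{LVDB2}. Lemma \ref{lmsingle} is a form of the invariance results of \cite{KELLER,LVDB1}. The complex of monomials appears in the work of Markl \cite{MARKL}, and the vanishing of the non-linear terms is analogous to Pirashvili's lemma in functor cohomology \cite{JP}. The reduction to ordinary rings is modelled on the cosimplicial resolutions in To\"en's theory of affine stacks \cite{TOEN}. We prove all these steps in the form in which we need them.

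\subsection*{Organisation of the paper}
Section \ref{sechoch} collects the formal properties of Hochschild complexes, and Section \ref{secfam} reduces the realisation problem to finding a suitable family of algebras. Section \ref{sectaut} constructs that family and proves Theorem \ref{introreal}. Section \ref{secbase} deals with other ground rings and proves Theorems \ref{introfields} and \ref{introops}.

\section{Hochschild complexes}\label{sechoch}

\subsection{Preliminaries}
We use the language of \cite{LUHTT,LU}. Categories are infinity-categories, all constructions are derived, and algebras are unital.

\begin{ntn}
We write $\Map$ for mapping spaces, $\Hom$ and $\End$ for mapping spectra, and $H^i=\pi_{-i}$. A spectrum is \emph{discrete} if its homotopy is concentrated in degree zero. The letter $k$ denotes an $\rE_\infty$-ring, and a $k$-algebra is an $\rE_1$-algebra in $\Mod_k$. For a field $k$, these are the $dg$-algebras, and the discrete ones are the ordinary algebras. We denote by $\Mod_A$ the category of right $A$-modules, and by $\Prl_k$ the category of presentable stable $k$-linear categories and colimit-preserving $k$-linear functors. We omit $k$ from the notation when $k=\bS$.
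\end{ntn}

By \cite[4.8.5]{LU}, the functor $A\mapsto(\Mod_A,A)$ from $k$-algebras to pointed objects of $\Prl_k$ is symmetric monoidal and fully faithful, and its right adjoint takes the endomorphisms of the marked object. Passing to algebra objects, we obtain an adjunction between $\rE_2$-algebras over $k$ and monoidal categories in $\Prl_k$. Its left adjoint is $R\mapsto\Mod_R$, and its right adjoint takes the endomorphisms of the unit.

\begin{opr}
For $\cC\in\Prl_k$, the \emph{Hochschild complex} $Z(\cC/k)$ is the $\rE_2$-algebra of endomorphisms of the unit $\id_\cC$ in the monoidal category $\Fun^L_k(\cC,\cC)$ of endomorphisms of $\cC$ in $\Prl_k$. We put $Z(A/k)=Z(\Mod_A/k)$ and $\HH^i=H^iZ$.
\end{opr}

Thus $Z(A/k)$ is the endomorphism spectrum of the bimodule $A$, and it is the centre of $A$ in the sense of \cite[5.3.1]{LU}. For an ordinary algebra over a field of characteristic zero, this $\rE_2$-structure induces the classical cup product and Gerstenhaber bracket \cite{FARR}.

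By adjunction, for any $\rE_2$-algebra $R$ over $k$ we have
\begin{equation}\label{equniv}
\Map(R,Z(\cC/k))\simeq\{\text{left actions of $\Mod_R$ on $\cC$ in $\Prl_k$}\}.
\end{equation}
We call such an action an \emph{$R$-linear structure}. For $X\in\cC$, the composite $R\to Z(\cC/k)\to\End(X)$ is induced by the functor $-\otimes X:\Mod_R\to\cC$.

An \emph{$R$-algebra} is an algebra $A$ in the monoidal category $\Mod_R$. Its right modules in $\Mod_R$ are the same as the right modules over its underlying $k$-algebra, so that $\Mod_A$ is $R$-linear. Conversely, every $R$-linear structure on the category of modules over a $k$-algebra arises in this way \cite[Proposition 4.8.5.8]{LU}.

\begin{opr}\label{defcentr}
Let $k\to T$ be a map of $\rE_2$-rings. Its \emph{centraliser} $\fz(T)$ is an $\rE_2$-algebra over $k$ representing the functor $R\mapsto\Map_{k/}(R,T)$, where the maps are those of $\rE_2$-rings under $k$.
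\end{opr}

Taking $R=k\otimes R_0$ shows that the underlying $\rE_2$-ring of $\fz(T)$ is the centraliser of \cite[5.3.1]{LU}. The existence of $\fz(T)$ for all $T$ will be part of Theorem \ref{thmbase}.

\begin{lemma}\label{lmcentr}
For $\cC\in\Prl_k$, the forgetful map $Z(\cC/k)\to Z(\cC)$ exhibits $Z(\cC/k)$ as the centraliser of the map $k\to Z(\cC)$ given by the $k$-linear structure.
\end{lemma}
\begin{proof}
Let $R$ be an $\rE_2$-algebra over $k$. A left $\Mod_R$-module in $\Prl_k$ is the same thing as a left $\Mod_R$-module in $\Prl$, the $k$-linear structure being recovered by restriction along $\Mod_k\to\Mod_R$. Applying (\ref{equniv}) over $k$ and over $\bS$, we identify $\Map(R,Z(\cC/k))$ with the fibre of $\Map(R,Z(\cC))\to\Map(k,Z(\cC))$ over the given structure.
\end{proof}

We shall also use two standard facts about totalisations.

\begin{lemma}\label{lmtot}
\begin{enumerate}
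\item Let $X^\bullet$ be a cosimplicial spectrum such that $H^s(\pi_jX^\bullet)=0$ for all $s>0$ and all $j$. Then $\pi_j\Tot X^\bullet\to H^0(\pi_jX^\bullet)$ is an isomorphism.
\item Totalisation commutes with filtered colimits of cosimplicial coconnective spectra.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the spectral sequence of the totalisation tower converges conditionally and degenerates at the second page, so it converges strongly \cite[Theorem 7.1]{BOARD}. In (2), the fibre of $\Tot\to\Tot_s$ has homotopy in degrees less than $-s$. Each homotopy group of $\Tot$ is therefore computed by a fixed finite limit.
\end{proof}

\subsection{Embeddings}

\begin{opr}
An \emph{embedding} $\cC\to\cD$ is a fully faithful functor between compactly generated stable categories that preserves colimits and compact objects.
\end{opr}

The category $\Mod_R$ is generated by its unit under shifts and colimits, so any $R$-linear structure on $\cD$ restricts to $\cC$. By (\ref{equniv}), this defines a map of $\rE_2$-rings $Z(\cD)\to Z(\cC)$, given on underlying spectra by restricting natural transformations. A $k$-linear embedding gives in the same way a map $Z(\cD/k)\to Z(\cC/k)$. Under Lemma \ref{lmcentr}, it is the induced map of centralisers.

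\begin{lemma}\label{lmsingle}
Let $\cC$ be a presentable stable category with a set $\{G_\alpha\}$ of compact generators, and put $B=\End(\bigoplus_\alpha G_\alpha)$. There is an embedding $\cC\to\Mod_B$ for which $Z(B)\to Z(\cC)$ is an equivalence. If all $\Hom(G_\alpha,G_\beta)$ are discrete, then so is $B$.
\end{lemma}
\begin{proof}
Let $\cC_0\subset\cC$ be the subcategory of compact objects, and $\cC_1\subset\cC$ the thick subcategory generated by $\bigoplus G_\alpha$. Then $\cC_0\subset\cC_1$, and $\mathrm{Ind}(\cC_1)\simeq\Mod_B$ by \cite[Theorem 7.1.2.1]{LU}. The embedding is $\mathrm{Ind}(\cC_0)\to\mathrm{Ind}(\cC_1)$. Denoting by $\iota:\cC_1\to\cC$ the inclusion, the restriction map becomes $\End(\iota)\to\End(\iota|_{\cC_0})$. Each object of $\cC$ is the colimit of the compact objects over it. Hence $\iota$ is left Kan extended from $\cC_0$, and the restriction is an equivalence. Finally, $B\simeq\prod_\alpha\bigoplus_\beta\Hom(G_\alpha,G_\beta)$.
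\end{proof}

\begin{rem}\label{remsingle}
It follows that any linear structure on $\cC$ extends uniquely to $\Mod_B$. In particular, if $\cC$ is $k$-linear, then $B$ is a $k$-algebra, and $Z(B/k)\simeq Z(\cC/k)$ by Lemma \ref{lmcentr}.
\end{rem}

\section{Families of algebras}\label{secfam}

\subsection{Sections over a poset}
A \emph{family} of $k$-algebras over a small category $I$ is a functor $i\mapsto A_i$ from $I$ to $k$-algebras. Equivalently, it is an algebra $A$ in $\Fun(I,\Mod_k)$ for the pointwise tensor product. In this section all tensor products and natural transformations are $k$-linear.

\begin{opr}
The \emph{Hochschild complex of the family} is the endomorphism spectrum $Z_I(A)$ of $A$ as an $A$-bimodule in $\Fun(I,\Mod_k)$. The \emph{category of sections} $\Sect(I,\Mod_A)$ is the category of right $A$-modules in $\Fun(I,\Mod_k)$.
\end{opr}

A section consists of modules $N_i\in\Mod_{A_i}$ and coherent maps $N_i\otimes_{A_i}A_j\to N_j$, whence the name. The bar resolution gives
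\begin{equation}\label{eqbar}
Z_I(A)\simeq\Tot\big([n]\mapsto\Hom_{\Fun(I,\Mod_k)}(A^{\otimes n},A)\big),
\end{equation}
with the usual Hochschild cofaces. The projection to the term $n=0$ is a map
\[
\epsilon:Z_I(A)\longrightarrow\varprojlim\nolimits_I A.
\]
Its target is the endomorphism spectrum of the section $A$, and $\epsilon$ forgets the left action.

\begin{prop}\label{propcomp}
Let $A$ be a family over a poset $P$, and $\cC=\Sect(P,\Mod_A)$. There is an equivalence of spectra $Z_P(A)\simeq Z(\cC/k)$ that identifies $\epsilon$ with evaluation at the section $A$.
\end{prop}
\begin{proof}
For $p\in P$, let $y_p\in\Fun(P,\Mod_k)$ be the object corepresenting evaluation at $p$. As $P$ is a poset, $y_p$ is constant with value $k$ on $P_{\geq p}$ and is zero elsewhere. The section $G_p=y_p\otimes A$ corepresents the evaluation $\ev_p:\cC\to\Mod_k$. By the Yoneda lemma,
\begin{equation}\label{eqev}
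\Hom(\ev_p,\ev_q)\simeq\Hom(G_q,G_p)\simeq
\begin{cases}A_q&\text{if }p\leq q,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

Consider the colimit-preserving functor $\Theta(M)=-\otimes_AM$ from $A$-bimodules to $\Fun^L_k(\cC,\cC)$. It sends $A$ to $\id_\cC$. We claim that
\begin{equation}\label{eqtheta}
\Hom(M,A)\longrightarrow\Hom(\Theta M,\id_\cC)
\end{equation}
is an equivalence for all $M$. The case $M=A$ gives the proposition.

It suffices to treat the generators $M=A\otimes y_p\otimes A$. The source of (\ref{eqtheta}) is then $A_p$. The functor $\Theta M$ sends a section $N$ to the free module on $N\otimes y_p$, and $N\otimes y_p$ is the left Kan extension of $N|_{P_{\geq p}}$. The target of (\ref{eqtheta}) is therefore $\End(e)$, where $e$ is the diagram
\[
e:P_{\geq p}\to\Fun_k^L(\cC,\Mod_k),\qquad q\mapsto\ev_q.
\]
The composite $A_p\to\End(e)\to\End(\ev_p)$ is the right action of $A_p$, which is the equivalence (\ref{eqev}). It remains to show that $\End(e)\to\End(\ev_p)$ is an equivalence.

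Since $p$ is initial in $P_{\geq p}$, this map is the precomposition with the canonical map from the constant diagram at $\ev_p$ to $e$. Its fibre is $\Hom(Q,e)$, where $Q_q$ is the cofibre of $\ev_p\to\ev_q$. For $p\leq q\leq r$, the map $\Hom(\ev_q,\ev_r)\to\Hom(\ev_p,\ev_r)$ is the identity of $A_r$ under (\ref{eqev}). Hence $\Hom(Q_q,\ev_r)=0$. The spectrum $\Hom(Q,e)$ is the limit of these spectra over the twisted arrow category of $P_{\geq p}$ \cite[Proposition 5.1]{GHN}, so it vanishes.
\end{proof}

\subsection{Resolving the base}
Let $R$ be an $\rE_2$-algebra over $k$. A family of $R$-algebras has an underlying family of $k$-algebras, to which we apply the definitions above.

\begin{opr}
A family $A$ of $R$-algebras over $I$ is \emph{tight} over $k$ if both the unit and $\epsilon$ are equivalences in the diagram
\[
R\longrightarrow\varprojlim\nolimits_IA\stackrel{\epsilon}{\longleftarrow}Z_I(A).
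\]
\end{opr}

This condition involves only the underlying spectra. It nevertheless suffices to recover the $\rE_2$-structure.

\begin{prop}\label{proptight}
Let $A$ be a family of $R$-algebras over $I$ that is tight over $k$. Then there exist a $k$-algebra $B$, an equivalence $R\simeq Z(B/k)$ of $\rE_2$-algebras over $k$, and an $R$-linear embedding $\Mod_{A_i}\to\Mod_B$ for each $i\in I$. If all $A_i$ are discrete, then $B$ can be taken discrete.
\end{prop}
\begin{proof}
Every small infinity-category $I$ admits a localisation functor $P\to I$ from a poset; see \cite{BARKAN} or \cite[6.3.7]{KERODON}. This functor is essentially surjective, and the pullback $\Fun(I,\Mod_k)\to\Fun(P,\Mod_k)$ is monoidal and fully faithful. The pullback thus changes none of the terms of (\ref{eqbar}), and we may assume that $I=P$.

The category $\cC=\Sect(P,\Mod_A)$ is equivalent to the category of right $A$-modules in $\Fun(P,\Mod_R)$. Indeed, both are monadic over $\Fun(P,\Mod_k)$, and the forgetful functor between them identifies the two monads with $-\otimes_kA$. Hence $\cC$ is $R$-linear, and we obtain a map of $\rE_2$-algebras $R\to Z(\cC/k)$. Its composite with the evaluation $Z(\cC/k)\to\End(A)=\varprojlim_PA$ is the unit. Both this composite and the evaluation are equivalences, by tightness and Proposition \ref{propcomp}. So $R\to Z(\cC/k)$ is an equivalence.

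The sections $G_p$ are compact generators of $\cC$. The $R$-linear functor $\cC\to\Mod_{A_p}$ of evaluation at $p$ has a left adjoint $L_p$ that sends $A_p$ to $G_p$. By (\ref{eqev}), $L_p$ is an embedding. It is $R$-linear, since the canonical map $L_p(M\otimes N)\to M\otimes L_pN$ is an equivalence for $M=R$ and hence for all $M\in\Mod_R$. We conclude by Lemma \ref{lmsingle} and Remark \ref{remsingle}, using (\ref{eqev}) for the discreteness.
\end{proof}

\section{The tautological family}\label{sectaut}

In this section, $R$ is an $\rE_2$-ring, and the tensor product of spectra is taken over $\bS$. The ring $k$ appears only as a coefficient. For Theorem \ref{introreal}, the reader may put $k=\bS$.

\subsection{Multilinear operations}
Denote by $U$ the forgetful functor from $R$-algebras to spectra, and by $T_R$ its left adjoint. We have
\[
UT_R(X)\simeq\bigoplus_{l\geq0}X^{\otimes l}\otimes R.
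\]
Call $T_R(X)$ a \emph{standard} algebra if $X$ is a finite sum of spheres of dimensions $\leq0$. This includes the initial algebra $T_R(0)=R$.

Let $I$ be any small full subcategory of $R$-algebras that contains the standard ones. The functor $U\otimes k$ on $I$ underlies a family of $R\otimes k$-algebras, which we call the \emph{tautological family}. For this family, the $n$-th term of (\ref{eqbar}) is
\[
C^n=\Hom_{\Fun(I,\Sp)}(U^{\otimes n},U\otimes k).
\]
A class $r\in\pi_*(R\otimes k)$ and a permutation $\sigma\in\Sigma_n$ give a class $r\,t_{\sigma(1)}\cdots t_{\sigma(n)}\in\pi_*C^n$: one permutes the factors, multiplies them, and multiplies the result by $r$.

\begin{prop}\label{propmono}
These classes define an isomorphism $\pi_*(R\otimes k)\otimes\bZ[\Sigma_n]\cong\pi_*C^n$. Its inverse evaluates an operation on the generators $t_1,\dots,t_n$ of $T_R(\bS^{\oplus n})$ and takes the multilinear part of the result.
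\end{prop}
\begin{proof}
Let each of $X_1,\dots,X_n$ be either zero or a sphere of dimension $\leq0$, and put
\[
\Phi(X_1,\dots,X_n)=\Hom_{\Fun(I,\Sp)}\Big(\bigotimes_{i=1}^n\Sigma^\infty\Map(X_i,U),\ U\otimes k\Big).
\]
The source is the total cofibre of the cube $S\mapsto\Sigma^\infty_+\prod_{i\in S}\Map(X_i,U)$, indexed by the subsets $S\subset\{1,\dots,n\}$. The functor $\prod_{i\in S}\Map(X_i,U)$ is corepresented by the standard algebra $T_R(\bigoplus_{i\in S}X_i)$. By the Yoneda lemma, $\Phi$ is the total fibre of the cube of projections $S\mapsto UT_R(\bigoplus_{i\in S}X_i)\otimes k$. That is, naturally in the $X_i$,
\begin{equation}\label{eqwords}
\Phi(X_1,\dots,X_n)\simeq\bigoplus_{w}X_{w_1}\otimes\dots\otimes X_{w_l}\otimes R\otimes k,
\end{equation}
where $w=w_1\dots w_l$ runs over the words in $1,\dots,n$ in which every letter occurs.

Any spectrum $E$ is naturally the colimit of the spectra $\Sigma^{-m}\Sigma^\infty\Map(\bS^{-m},E)$ for $m\geq0$. The transition maps come from the squares exhibiting $\bS^{-m}$ as the suspension of $\bS^{-m-1}$. Applying this to each factor of $U^{\otimes n}$, we get
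\[
C^n\simeq\varprojlim\nolimits_m\Sigma^{nm}\Phi(\bS^{-m},\dots,\bS^{-m}).
\]
Each map of this tower is the composite of the canonical suspension maps
\[
\Sigma\Phi(\dots,X,\dots)\to\Phi(\dots,\Sigma X,\dots)
\]
in the $n$ variables. Suspension maps are natural in the reduced functor, so they respect the decomposition (\ref{eqwords}).

For the functor $X\mapsto X^{\otimes d}$, the suspension map is the smash product of $X^{\otimes d}$ with the diagonal $S^1\to S^d$. It is an equivalence for $d=1$, and it is null for $d\geq2$. Our tower is therefore the sum of two towers. The one given by the words with a repeated letter has null transition maps, and its limit is zero. The one given by the permutations is constant with value $\bigoplus_{\Sigma_n}R\otimes k$.

Consequently, projecting $C^n$ to the stage $m=0$ and then to the multilinear words is an equivalence. This projection is the evaluation described in the statement. It sends the class $r\,t_{\sigma(1)}\cdots t_{\sigma(n)}$ to the monomial of the same name.
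\end{proof}

The cofaces of $\pi_*C^\bullet$ can now be computed in the rings $\pi_*(UT_R(\bS^{\oplus n})\otimes k)$, in which the $t_i$ commute with $\pi_*(R\otimes k)$. They leave the coefficient $r$ unchanged. To describe their effect on monomials, write $\sigma\in\Sigma_n$ as the \emph{framed word}
\[
t_0\,t_{\sigma(1)}\cdots t_{\sigma(n)}\,t_{n+1}.
\]
For $0\leq i\leq n+1$, the coface $d^i$ raises all indices greater than $i$ by one and replaces $t_i$ by $t_it_{i+1}$.

\begin{lemma}\label{lmperm}
For any abelian group $M$, the complex $M\otimes\bZ[\Sigma_\bullet]$ with the differential $\sum(-1)^id^i$ has $H^0=M$ and no other cohomology.
\end{lemma}
\begin{proof}
Cut a framed word into its maximal runs $t_at_{a+1}\cdots t_b$. Number the runs by increasing indices of their letters, and call the order in which they appear in the word its \emph{pattern}. A coface lengthens one run and preserves the pattern. Hence the complex is a direct sum over the patterns.

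Let $L$ be the complex with $L^l=\bZ$ for $l\geq1$, whose differential on $L^l$ is $\sum_{i=0}^{l-1}(-1)^i$. It has the form $\bZ\stackrel1\to\bZ\stackrel0\to\bZ\stackrel1\to\cdots$ and is contractible. For a pattern with $s\geq2$ runs, the lengths of the runs are arbitrary positive integers, and the corresponding summand is a shift of the contractible complex $M\otimes L^{\otimes s}$. For the pattern with one run, the length is $n+2\geq2$, and the summand is $M\stackrel0\to M\stackrel1\to M\stackrel0\to\cdots$, starting in degree zero.
\end{proof}

\begin{corr}\label{corrtight}
The tautological family over $I$ is tight over $k$.
\end{corr}
\begin{proof}
Since $I$ contains the initial algebra, the unit $R\otimes k\to C^0$ is an equivalence. The map $\Tot C^\bullet\to C^0$ is an equivalence by Proposition \ref{propmono} and Lemmas \ref{lmperm} and \ref{lmtot}(1).
\end{proof}

\subsection{Discrete resolutions}
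We now assume that $R$ is coconnective, and replace the standard algebras by discrete ones. An $R$-algebra is called discrete if its underlying spectrum is.

\begin{lemma}\label{lmdisc}
Every standard algebra $F$ admits a coaugmented cosimplicial $R$-algebra $F\to D^\bullet$ such that
\begin{enumerate}
\item each $D^m$ is discrete,
\item the map $UF\to\Tot UD^\bullet$ is an equivalence,
\item for each discrete $R$-algebra $A$, the map $|\Map(D^\bullet,A)|\to\Map(F,A)$ is an equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cN\subset\Mod_R$ be the smallest full subcategory that contains $0$ and all $\Sigma^{-d}R$ with $d\geq0$, and is closed under extensions and filtered colimits. Its objects are coconnective. It is closed under sums and under $\otimes_R$, and it contains $F$.

We construct a sequence $D_0\to D_1\to\cdots$ of cosimplicial $R$-algebras with values in $\cN$, starting from the constant one $D_0=F$. Given $D_i$, let $J$ be the set of triples $(n,d,c)$ with $n,d\geq0$ and $c\in\pi_{-d-1}UD_i^n$. The classes $c$ define a map of cosimplicial spectra
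\[
X^\bullet=\bigoplus_{(n,d,c)\in J}\Sigma^{-d-1}\Sigma^\infty_+\Delta([n],[\bullet])\longrightarrow UD_i^\bullet.
\]
Let $D_{i+1}$ be the pushout of $D_i\leftarrow T_R(X)\to T_R(0)$. As a cosimplicial module, it has an exhaustive increasing filtration that starts with $D_i$ and has the successive quotients
\begin{equation}\label{eqgr}
(\Sigma X)^{\otimes l}\otimes D_i^{\otimes_R(l+1)},\qquad l\geq1.
\end{equation}
This is the usual filtration of a cell attachment, as in \cite[Section 6]{SS}. To obtain it, form the pushout in filtered algebras, giving $D_i$ and $X$ the constant filtration and filtering the zero object as $X\to0\to0\to\cdots$. The associated graded algebra is the coproduct of $D_i$ with the free algebra on $\Sigma X$ in weight one, and its part of weight $l$ is (\ref{eqgr}).

Each $\Sigma X^m$ is a sum of spheres of dimensions $\leq0$, so $D_{i+1}$ takes values in $\cN$. Put $D=\varinjlim D_i$. Its terms are coconnective, and every class of negative degree in $\pi_*UD_i^n$ dies in $UD_{i+1}^n$. This proves (1).

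The homotopy groups of (\ref{eqgr}) are sums of cosimplicial abelian groups of the form $\bZ[\Delta([n],[\bullet])]\otimes M^\bullet$. The first factor is a projective cosimplicial abelian group. Its normalisation is thus a projective object among non-negatively graded cochain complexes, and so is contractible. By the Eilenberg--Zilber theorem, the tensor product has no cohomology in any degree. Lemma \ref{lmtot}(1) shows that (\ref{eqgr}) has zero totalisation, and Lemma \ref{lmtot}(2) then gives (2).

For (3), call a map of simplicial spaces a \emph{hypercover} if all its relative matching maps are surjective on $\pi_0$. This is a right lifting property, so hypercovers are stable under pullbacks, compositions and limits of towers. The map $\Map(D_{i+1}^\bullet,A)\to\Map(D_i^\bullet,A)$ is a pullback of $*\to K_\bullet$, where
\[
K_m=\Map(X^m,UA)=\prod_{(n,d,c)\in J}K(\pi_0A,d+1)^{\Delta([n],[m])}.
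\]
The matching object of $K_\bullet$ at $[m]$ is the analogous product over the non-surjective maps $[n]\to[m]$. The relative matching map of $*\to K_\bullet$ is therefore the base point of the product over the surjective maps, and this product is connected. It follows that $\Map(D^\bullet,A)$ is a hypercover of the constant simplicial space $\Map(F,A)$. By \cite[Lemma 6.5.3.11]{LUHTT} and Whitehead's theorem, its realisation is $\Map(F,A)$.
\end{proof}

\begin{corr}\label{corrdisc}
Let $R$ be coconnective, and let $k$ be either $\bS$ or a field of characteristic zero. Then there is a family of discrete $R\otimes k$-algebras that is tight over $k$.
\end{corr}
\begin{proof}
Choose a resolution $F\to D^\bullet$ for each standard $F$. Let $I_0$ be the full subcategory spanned by the terms of these resolutions, and let $I$ be obtained by adding the standard algebras. As a spectrum, $k$ is a filtered colimit of finite sums of copies of $\bS$. Hence $U\otimes k$ takes discrete values on $I_0$, and $UF\otimes k\simeq\Tot(UD^\bullet\otimes k)$ by Lemmas \ref{lmdisc}(2) and \ref{lmtot}(2).

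By Lemma \ref{lmdisc}(3) and the Yoneda lemma, the right Kan extension of $(U\otimes k)|_{I_0}$ takes at $F$ the value
\[
\Hom_{\Fun(I_0,\Sp)}\big(\Sigma^\infty_+\Map(F,-),U\otimes k\big)\simeq\Tot(UD^\bullet\otimes k)\simeq UF\otimes k.
\]
So the functor $U\otimes k$ on $I$ is right Kan extended from $I_0$. Restriction to $I_0$ then changes none of the spectra $C^n$, and the claim follows from Corollary \ref{corrtight}.
\end{proof}

\subsection{The realisation theorem}

\begin{thm}\label{thmreal}
Let $R$ be an $\rE_2$-ring.
\begin{enumerate}
\item For any $\rE_\infty$-ring $k$, there are a $k$-algebra $B$ and an equivalence $R\otimes k\simeq Z(B/k)$ of $\rE_2$-algebras over $k$.
\item If $R$ is coconnective, and $k$ is $\bS$ or a field of characteristic zero, then $B$ can be taken discrete.
\item Let $\cC$ be a compactly generated stable category and $f:R\to Z(\cC)$ a map of $\rE_2$-rings. Then there are a ring spectrum $B$, an embedding $\cC\to\Mod_B$ and an equivalence of $\rE_2$-rings $R\simeq Z(B)$ that identifies $f$ with the restriction map.
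\end{enumerate}
\end{thm}
\begin{proof}
For (1) and (2), apply Proposition \ref{proptight} to the families of Corollaries \ref{corrtight} and \ref{corrdisc}. For (3), Lemma \ref{lmsingle} allows us to assume that $\cC=\Mod_A$. The map $f$ then makes $A$ an $R$-algebra. Choose $I$ to contain $A$ along with the standard algebras. Proposition \ref{proptight} with $k=\bS$ gives $R\simeq Z(B)$ and an embedding $\Mod_A\to\Mod_B$. The $R$-linearity of this embedding says that $f$ is the restriction map.
\end{proof}

\section{Other ground rings}\label{secbase}

\subsection{Centralisers}

\begin{thm}\label{thmbase}
Let $k$ be an $\rE_\infty$-ring. Every map of $\rE_2$-rings $k\to T$ has a centraliser. An $\rE_2$-algebra over $k$ is equivalent to $Z(B/k)$ for some $k$-algebra $B$ iff it is equivalent to $\fz(T)$ for some $k\to T$. One can choose $B$ discrete iff one can choose $T$ coconnective.
\end{thm}
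\begin{proof}
Given $k\to T$, Theorem \ref{thmreal} provides a ring spectrum $B$ with $Z(B)\simeq T$, which is discrete if $T$ is coconnective. The map $k\to Z(B)$ makes $B$ a $k$-algebra, and $Z(B/k)$ is a centraliser of $k\to T$ by Lemma \ref{lmcentr}. Conversely, given $B$, take $T=Z(B)$. If $B$ is discrete, then $T$ is the endomorphism spectrum of a discrete module over the connective ring $B\otimes B^\op$, and so is coconnective.
\end{proof}

\begin{lemma}\label{lmalg}
Let $k$ be a field algebraic over $\bQ$. Then $\fz(T)\to T$ is an equivalence for every $k\to T$. Consequently, the canonical map $R\to\fz(R)$ is an equivalence for every $\rE_2$-algebra $R$ over $k$.
\end{lemma}
\begin{proof}
By the preceding proof, $\fz(T)\to T$ has the form $Z(B/k)\to Z(B)$. We have $k\otimes k=k\otimes_\bQ k$. Since $k$ is a union of finite separable extensions of $\bQ$, the multiplication $k\otimes k\to k$ is a localisation at a set of idempotents. Its base change is $B\otimes B^\op\to B\otimes_kB^\op$, so restriction of modules along the latter map is fully faithful. This proves the first claim. The second follows because the composite $R\to\fz(R)\to R$ is the identity.
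\end{proof}

\subsection{Obstructions over fields}
We recall the brace formalism of \cite{GJ,GV}. For a free graded module $V$ over a commutative ring, put
\[
\fg(V)=\prod_{n\geq0}\Hom(V[1]^{\otimes n},V[1]),
\]
where $\Hom$ now denotes the graded module of linear maps. The braces $x\{y_1,\dots,y_n\}$ define an associative product on the tensor coalgebra of $\fg(V)$, making it a bialgebra. The elements of $\fg(V)$ are primitive, their commutator is the Gerstenhaber bracket, and the square of an odd element $m$ is $m\{m\}$. For $x\in\fg(V)$, the operator $\ad x$ is both a derivation and a coderivation. Its components are $y\mapsto[x,y]$ and, for $n\geq2$, the maps $(y_1,\dots,y_n)\mapsto x\{y_1,\dots,y_n\}$.

If $m$ has degree one and $m\{m\}=0$, then $\ad m$ is a differential on this bialgebra. It follows that the cohomology of $\fg(V)[-1]$ with respect to $[m,-]$ has an associative and graded commutative product $\pm m\{x,y\}$. This does not require the component of $m$ with $n=0$ to vanish. When $m$ encodes a $dg$-algebra $A$ over a field, one obtains the ring $\HH^*(A/k)$.

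\begin{prop}\label{propobs}
Let $k$ be a field that is not algebraic over $\bQ$. There is a finite-dimensional commutative $k$-algebra $R$ which, placed in degree zero, is not isomorphic to the graded $k$-algebra $\HH^*(A/k)$ for any $dg$-algebra $A$.
\end{prop}
\begin{proof}
In each of the two cases below, we assume that $\HH^*(A/k)\cong R$, and denote by $m\in\fg=\fg(A)$ the structure element.

\emph{Case 1: characteristic zero.} Choose a transcendental $t\in k$ and a derivation $\delta$ of $k$ with $\delta t=1$. Put
\[
f=x^4+tx^2y^2+y^4,\qquad R=k[x,y]/\big((f)+(x,y)^5\big).
\]
After choosing a homogeneous basis of $A$, let $\delta$ act on the coefficients of the elements of $\fg$. This action satisfies the Leibniz rule for all braces. Differentiating $m\{m\}=0$ shows that $\delta m$ is a cocycle. Since $\HH^2=0$, we have $\delta m=[m,c]$ with $c$ of degree zero. Then
\[
[\delta+\ad c,\ad m]=\ad(\delta m+[c,m])=0.
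\]
The linear component of this identity says that $\nabla=\delta+[c,-]$ commutes with the Hochschild differential. The quadratic component says that $\nabla$ is a derivation of the cup product up to homotopy. Thus $\delta$ extends to a derivation $\nabla$ of $R$.

Represent $\nabla x$ and $\nabla y$ by polynomials $a$ and $b$. Applying $\nabla$ to the relation $f=0$ gives $x^2y^2+af_x+bf_y\in(f)+(x,y)^5$. Take the component of degree four and use $4f=xf_x+yf_y$. We find that $x^2y^2$ is a linear combination of
\[
xf_x=4x^4+2tx^2y^2,\qquad yf_y=4y^4+2tx^2y^2,\qquad yf_x,\qquad xf_y.
\]
The last two polynomials involve only $x^3y$ and $xy^3$. Comparing the coefficients of $x^4$, $y^4$ and $x^2y^2$ gives a contradiction.

\emph{Case 2: characteristic $p$.} We use a well-known non-liftable algebra \cite{BO,ZD}. Writing $u=x_1x_2$, $v=x_3x_4$ and $w=x_5x_6$, put
\[
R=k[x_1,\dots,x_6]/(x_1^p,\dots,x_6^p,\ u+v+w).
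\]
Let $\Lambda$ be a Cohen ring of $k$ modulo $p^2$. Lift the graded vector space $A$ to a free $\Lambda$-module $\tilde A$, and put $\tilde\fg=\fg(\tilde A)$. There is an exact sequence
\begin{equation}\label{eqlift}
0\to\fg\stackrel p\to\tilde\fg\to\fg\to0.
\end{equation}
For any lift $\tilde m$ of $m$, we have $\tilde m\{\tilde m\}=p\,o$ with $o\in\fg$. As $\tilde m$ commutes with its square, $o$ is a cocycle. Since $\HH^3=0$, we can write $o=[m,c]$, and replacing $\tilde m$ by $\tilde m-pc$ gives $\tilde m\{\tilde m\}=0$.

Now (\ref{eqlift}) is a sequence of complexes, and $\tilde R=H^0(\tilde\fg[-1])$ has a commutative associative product that lifts the product of $R$. As $\HH^{-1}=\HH^1=0$, we get an exact sequence $0\to R\stackrel p\to\tilde R\to R\to0$.

Lift the $x_i$ to $\tilde R$, and let $\tilde u,\tilde v,\tilde w$ be the corresponding products. The elements $\tilde x_i^p$ and $\tilde u+\tilde v+\tilde w$ lie in $p\tilde R$. Hence the $p$-th powers of $\tilde u$, $\tilde v$, $\tilde w$ and $\tilde u+\tilde v+\tilde w$ all vanish. Consider the integral polynomial $\phi(a,b)=((a+b)^p-a^p-b^p)/p$. We obtain $p\,(\phi(\tilde u,\tilde v)+\phi(\tilde u+\tilde v,\tilde w))=0$, and so
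\[
\phi(u,v)+\phi(u+v,w)=0\quad\text{in }R.
\]
The second term equals $\phi(-w,w)$, which is a multiple of $w^p=0$. Thus $\phi(u,v)=0$.

Grade $R$ by $\bZ^3$, giving $x_{2i-1}$ the degree $e_i$ and $x_{2i}$ the degree $-e_i$. The part of degree zero is $k[u,v]/(u^p,v^p)$. In this ring $\phi(u,v)\neq0$, because its coefficient at $u^{p-1}v$ is $1$. This is a contradiction.
\end{proof}

\begin{thm}\label{thmfields}
For a field $k$, the following are equivalent:
\begin{enumerate}
\item $k$ is algebraic over $\bQ$,
\item every $\rE_2$-algebra over $k$ is the Hochschild complex of a $dg$-algebra,
\item every coconnective $\rE_2$-algebra over $k$ is the Hochschild complex of an ordinary algebra,
\item every non-negatively graded Gerstenhaber algebra over $k$ is the Hochschild cohomology of an ordinary algebra.
\end{enumerate}
Over any field of characteristic zero, (2), (3) and (4) hold for the algebras obtained by extension of scalars from $\bQ$.
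\end{thm}
\begin{proof}
Theorem \ref{thmbase} and Lemma \ref{lmalg} show that (1) implies (2) and (3). The operad $\rE_2$ is formal over $\bQ$ \cite{TAM,FRESSE}, so in characteristic zero every Gerstenhaber algebra is the cohomology of an $\rE_2$-algebra. Hence (1) also implies (4). A commutative algebra in degree zero is a coconnective $\rE_2$-algebra, and a Gerstenhaber algebra with zero bracket. By Proposition \ref{propobs}, each of (2), (3) and (4) implies (1). The last assertion follows from Theorem \ref{thmreal} and formality.
\end{proof}

\subsection{Natural operations}

\begin{opr}
A \emph{natural operation} of type $(i_1,\dots,i_n;j)$ over $k$ assigns to each compactly generated $\cC\in\Prl_k$ a map of sets
\[
\theta:\HH^{i_1}(\cC/k)\times\dots\times\HH^{i_n}(\cC/k)\to\HH^j(\cC/k),
\]
in such a way that these maps commute with restriction along $k$-linear embeddings.
\end{opr}

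Let $F$ be the free $\rE_2$-algebra over $k$ on classes of cohomological degrees $i_1,\dots,i_n$. A tuple $z$ in the source of $\theta$ is the same as a homotopy class of maps $F\to Z(\cC/k)$. By Lemma \ref{lmcentr}, it is also the same as a homotopy class of maps $z^\flat:F\to Z(\cC)$ of $\rE_2$-rings under $k$. Applying $\fz$ gives a map $\fz(z^\flat):\fz(F)\to Z(\cC/k)$. Each class $\xi\in H^j\fz(F)$ therefore defines a natural operation
\[
\theta_\xi(z)=\fz(z^\flat)(\xi).
\]
The classes in the image of $F\to\fz(F)$ give the operations that come from the $\rE_2$-structure.

\begin{thm}\label{thmops}
The assignment $\xi\mapsto\theta_\xi$ is a bijection between $H^j\fz(F)$ and the natural operations of type $(i_1,\dots,i_n;j)$. Moreover,
\[
\fz(F)\simeq\Hom_k(k\otimes_{\THH(k)}k,F).
\]
\end{thm}
\begin{proof}
Call a pair $(\cC,z)$ \emph{universal} if $z^\flat$ is an equivalence. Every pair is the restriction of a universal pair along a $k$-linear embedding. To see this, apply Theorem \ref{thmreal}(3) to $z^\flat$, and give $\Mod_B$ the $k$-linear structure $k\to F\simeq Z(B)$. In particular, universal pairs exist.

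Let $\theta$ be a natural operation. For a universal pair $(\cC,z)$, there is a unique class $\xi$ such that $\theta(z)=\theta_\xi(z)$. By naturality, the same equality holds for all restrictions of this pair. Any two universal pairs $(\cC_1,z_1)$ and $(\cC_2,z_2)$ are restrictions of $(\cC_1\times\cC_2,(z_1,z_2))$, and hence of a common universal pair. So $\xi$ does not depend on the universal pair, and $\theta=\theta_\xi$ on all pairs. This proves the first claim.

By \cite[Theorem 5.3.1.30]{LU}, the spectrum $\fz(F)$ is the spectrum of maps from $k$ to $F$ in the category of $\rE_2$-modules over the $\rE_2$-ring $k$. By \cite[Proposition 3.16]{FRANCIS}, this is the category of modules over the factorisation homology $\int_{S^1\times\mathbb R}k\simeq\THH(k)$. Both $k$ and $F$ come from $\rE_2$-modules over the unit of $\Mod_k$, so $\THH(k)$ acts on them through the augmentation $\THH(k)\to k$. The formula follows by adjunction.
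\end{proof}

\begin{corr}\label{corrops}
Let $k$ be a field. The space of natural operations of type $(i_1,\dots,i_n;j)$ is isomorphic to
\[
\prod_{r\geq0}\Hom_k(\Sym^r\Omega^1_{k/\bQ},H^{j-2r}F)
\]
if $k$ has characteristic zero, and to $H^jF\oplus H^{j-3}F$ if $k$ is perfect of characteristic $p$. If $k$ is algebraic over $\bQ$, then all natural operations come from the $\rE_2$-structure.
\end{corr}
\begin{proof}
We compute $\pi_*(k\otimes_{\THH(k)}k)$ by the K\"unneth spectral sequence. In characteristic zero, the Hochschild--Kostant--Rosenberg theorem identifies $\pi_*\THH(k)$ with the exterior algebra on $\Omega^1_{k/\bQ}$ in degree one. The Tor groups are $\Sym^r\Omega^1_{k/\bQ}$, in total degree $2r$. For perfect $k$ of characteristic $p$, B\"okstedt's theorem says that $\pi_*\THH(k)$ is a polynomial ring over $k$ on one class of degree two; see \cite{HM}. The Tor groups are two copies of $k$, in total degrees $0$ and $3$. In both cases the spectral sequence degenerates for degree reasons, and we apply Theorem \ref{thmops}. The last claim follows from Lemma \ref{lmalg}.
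\end{proof}

\end{document}
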